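\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\M{\mathcal M}
\def\X{\mathcal X}
\def\one{\mathbf 1}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[Evaporation, collapse and massless singularities]{Evaporation, collapse and massless singularities for the\\ gravitational Vlasov--Poisson--Fokker--Planck system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the long-time behavior of the gravitational Vlasov--Poisson--Fokker--Planck system in $\R^3$, for data of any size and without symmetry. Every solution sheds a Gaussian halo of positive mass, and there are exactly three outcomes. The solution may disperse regularly. It may form a core of positive mass and radius of order $e^{-2t}$. Or it may converge to the Gaussian in $L^1$ while its density becomes unbounded. The first two behaviors are stable, and the third occurs on every path of data joining them. Near this threshold there are cores of arbitrarily small mass. For radial data we show that all the mass outside the halo converges to a Dirac mass.
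\end{abstract}
\maketitle

\section{Introduction}

Let $W(x)=-1/|x|$ be the Newtonian \emph{interaction potential} on $\R^3$ and let $\eps>0$ be a \emph{temperature}. We study probability densities $f(t,x,v)$ solving the \emph{Vlasov--Poisson--Fokker--Planck system}
\begin{equation}\label{vpfp}
\partial_tf+v\cdot\nabla_xf+F\cdot\nabla_vf=\nabla_v\cdot(vf+\eps\nabla_vf),\qquad F=-\nabla W*\rho,\qquad \rho=\int f\,dv.
\end{equation}
The mass, the friction and the gravitational constant have been normalized by a choice of units. Solutions are global \cite{Bou} and dissipate the \emph{free energy}
\begin{equation}\label{free}
\mathcal F(f)=\frac12\iint|v|^2f\,dx\,dv+\frac12\iint W(x-y)\rho(x)\rho(y)\,dx\,dy+\eps\iint f\log f\,dx\,dv.
\end{equation}
This functional is unbounded below both under concentration and under spreading, and there are no steady states. This paper determines what the solutions do as $t\to\infty$.

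The system describes self-gravitating Brownian particles and goes back to Chandrasekhar \cite{Cha}. Its long-time behavior was first studied by Bouchut and Dolbeault \cite{BD}; see also \cite{Dol}. They proved convergence to equilibrium for repulsive forces in a confining potential and examined the steady states of the attractive problem. Rates of convergence under confinement are obtained in perturbative regimes in \cite{HT,GH}. Without confinement, Gaussian asymptotics have been established for small or suitably decaying solutions \cite{CSV,Car,Kag}. Finite-time blow-up occurs for attractive potentials more singular than the Newtonian one in $\R^3$ \cite{CJ}. For \eqref{vpfp} and its overdamped limit, evaporation and collapse are discussed by formal and numerical methods in \cite{CRS,CS}. We know of no published description of general solutions of \eqref{vpfp}, or of the transition between these two behaviors.

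The first main result (Theorems \ref{thm:class} and \ref{thm:threshold}) gives such a description. Write
\[
\M(v)=(2\pi\eps)^{-3/2}e^{-|v|^2/(2\eps)},\qquad \Gamma(t,x,v)=\M(v)\,(4\pi\eps t)^{-3/2}e^{-|x|^2/(4\eps t)}.
\]
Every solution belongs to exactly one of three classes.
\begin{itemize}
\item[(E)] \emph{Regular evaporation}: $\|f(t)-\Gamma(t)\|_{1}\to0$ and $\|F(t)\|_\infty=O(1/t)$.
\item[(S)] \emph{Massless singularity}: $\|f(t)-\Gamma(t)\|_{1}\to0$, but $\int_t^{t+1}\|F(s)\|_\infty^2\,ds\to\infty$.
\item[(C)] \emph{Core collapse}: a positive mass concentrates at the scale $e^{-2t}$, and the energy is asymptotic to $-Ae^{2t}$ for some $A>0$.
\end{itemize}
Classes (E) and (C) are open. The dilations of any initial datum meet both of them, and therefore meet (S). In particular, solutions that lose all their mass to infinity and still blow up in infinite time do exist. Near them there are collapsing solutions with arbitrarily small cores. This is reminiscent of H\'enon's evaporating cluster \cite{Hen} and of critical collapse in general relativity \cite{Cho}, although we use neither.

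The second main result (Theorems \ref{thm:halo} and \ref{thm:collapse}) is that every solution, collapsing or not, develops a halo $m\Gamma$ with $0<m\le1$. Moreover, $m<1$ if and only if an explicit combination of the energy and the second moments becomes negative.

The third main result (Theorem \ref{thm:radial}) concerns radial data. For these, the remaining mass $1-m$ converges to a Dirac mass at the origin. We do not prove this without symmetry, and we do not determine the blow-up rate in class (S).

Our strategy comes from the work of Carrillo, Delgadino and Patacchini \cite{CDP} on ground states of aggregation-diffusion energies. They differentiate the free energy along dilations, which compares $\nabla W(z)\cdot z$ with the temperature \cite[Theorem 4.1]{CDP}. They also exclude critical points by observing that a Gibbs state with bounded potential cannot have finite mass \cite[Theorem 3.1]{CDP}. We turn both arguments into statements about the flow. The dilation derivative is the time derivative of an explicit quantity, and this shows that a solution either collapses or is close to local equilibrium at most times; see Section 5. A version of the Gibbs argument that is uniform over all density levels then shows that, in the second case, no mass stays bound; see Section 4.

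Section 2 contains notation and standard facts on the Cauchy problem.

\section{Preliminaries}

Constants $C$ may depend on $\eps$. They may also depend on the solution, unless stated otherwise. We write $\rho_g=\int g\,dv$ and $\Phi=|\cdot|^{-1}*\rho$, so that $F=\nabla\Phi$. Splitting the kernel at a suitable radius gives
\begin{equation}\label{interp}
\big\||\cdot|^{-2}*w\big\|_\infty\le C\|w\|_4^{8/9}\|w\|_1^{1/9}.
\end{equation}

\subsection{Solutions}
Let $\X$ be the set of probability densities $f_0$ on $\R^3\times\R^3$ with
\[
\|f_0\|_\X:=\|f_0\|_\infty+\int\esssup_xf_0\,dv+\iint(|x|^2+|v|^7)f_0\,dx\,dv<\infty.
\]
We give $\X_R=\{\|f_0\|_\X\le R\}$ the metric of $L^1((1+|x|^2+|v|^2)\,dx\,dv)$. Bouchut \cite{Bou} proved that a nonnegative $f_0\in L^1\cap L^\infty$ with a finite velocity moment of order greater than $6$ generates a unique solution $f\in C([0,\infty);L^1)$ for which $F$ is bounded on $[0,T]\times\R^3$ for all $T$. By a \emph{solution} we mean this one, with $f_0\in\X$.

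With $F$ regarded as given, let $U(t,s)$ be the solution operator of the linear equation \eqref{vpfp}. It propagates the law of the Langevin process
\begin{equation}\label{sde}
dX=V\,dt,\qquad dV=(F(t,X)-V)\,dt+\sqrt{2\eps}\,dB,
\end{equation}
so it preserves order and mass. If $g_s\in L^1\cap L^\infty$, then $g(t)=U(t,s)g_s$ satisfies $\|g(t)\|_\infty\le e^{3(t-s)}\|g_s\|_\infty$, and $\nabla_vg\in L^2((s,T)\times\R^6)$ for all $T$; see \cite{Deg,Bou,BD}. Mollifying in $(t,x)$ then shows that $C^2$ functions of $(t,x,v,g)$ obey the usual chain rule in the sense of distributions.

\subsection{Moments and dilations}
Define
\[
K=\frac12\iint|v|^2f,\quad P=\frac12\int\rho\Phi,\quad E=K-P,\quad I=\frac12\iint|x|^2f,\quad J=\iint x\cdot v\,f.
\]
Note that $\|F\|_2^2=8\pi P$. The energy and virial identities (see \cite{BD,CS,CJ}) are
\begin{equation}\label{ode}
E'=3\eps-2K,\qquad I'=J,\qquad J'=2K-P-J,
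\end{equation}
and the free energy inequality \cite{BD} is
\begin{equation}\label{diss}
\mathcal F(f(t))+\int_0^tD\le\mathcal F(f_0),\qquad D=\eps^2\iint\Big|\nabla_v\log\frac f\M\Big|^2f\,dx\,dv.
\end{equation}
For the dilations $f^\lambda(x,v)=\lambda^{-3}f(x/\lambda,v)$, the identities \eqref{ode} give
\begin{equation}\label{dil}
(E+J+I)'=3\eps-P=-\frac{d}{d\lambda}\mathcal F(f^\lambda)\Big|_{\lambda=1}.
\end{equation}
We also use the classical interpolation and Hardy--Littlewood--Sobolev bounds
\begin{equation}\label{hls}
\|\rho\|_{5/3}\le C\|f\|_\infty^{2/5}K^{3/5},\qquad P\le C\|\rho\|_{6/5}^2\le C\|\rho\|_{5/3}^{5/6}\le C\|f\|_\infty^{1/3}K^{1/2}.
\end{equation}

\subsection{The free evolution}
Let $S(\tau)$ be the solution operator for $F=0$. We call \eqref{sde} with $F=0$ the \emph{free process}.

\begin{lemma}\label{lem:free}
Let $0\le g\in L^1$ and $G=S(\tau)g$. With $C$ depending only on $\eps$, the following hold.
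\begin{itemize}
\item[(a)] $\rho_G\le\int\esssup_xg\,dv$, and $\rho_G\le C\tau^{-3/2}\|g\|_1$ for $\tau\ge1$.
\item[(b)] $\int|\nabla_vG|\,dv\le C(1+\tau^{-1/2})\rho_G$.
\item[(c)] $\|S(\tau)\nabla_v\cdot w\|_1\le C(1+\tau^{-1/2})\|w\|_1$ for vector fields $w\in L^1$.
\item[(d)] For fixed $s$, $S(t-s)g-\|g\|_1\Gamma(t)\to0$ in $L^1$ as $t\to\infty$. The same holds if $g$ is a Dirac mass.
\end{itemize}
\end{lemma}

\begin{proof}
Started at $(x,v)$, the free process is Gaussian with mean $(x+(1-e^{-\tau})v,e^{-\tau}v)$. Each pair $(X_i,V_i)$ has covariance
\[
\eps\begin{pmatrix}2\tau-3+4e^{-\tau}-e^{-2\tau}&(1-e^{-\tau})^2\\(1-e^{-\tau})^2&1-e^{-2\tau}\end{pmatrix},
\]
whose entries behave like $\frac23\eps\tau^3$, $\eps\tau^2$ and $2\eps\tau$ as $\tau\to0$. Integrating the kernel in the final velocity gives (a). Differentiating it in the initial velocity gives (c). The conditional variance of $V_i$ given $X_i$ is at least $c\min\{\tau,1\}$, which gives (b). For a Dirac mass, (d) follows by rescaling $x$ by $\sqrt t$ and applying Scheff\'e's lemma. The general case follows by dominated convergence.
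\end{proof}

\subsection{Change of measure and continuous dependence}
By Girsanov's theorem \cite[Section 3.5]{KS}, on a bounded time interval $[s,t]$ the law of \eqref{sde} has the positive density
\[
Z_t=\exp\Big(\frac1{\sqrt{2\eps}}\int_s^tF\cdot dB-\frac1{4\eps}\int_s^t|F|^2\Big)
\]
with respect to the law of the free process. In particular, $f(t)>0$ almost everywhere for $t>0$.

\begin{lemma}\label{lem:gir}
Let $y(t)=\int_s^t\|F\|_\infty^2$, $G(t)=S(t-s)f(s)$ and $1<q<\infty$. With $C$ depending only on $\eps$,
\[
\|\rho(t)\|_q\le e^{(q-1)y(t)/(4\eps)}\|\rho_G(t)\|_\infty^{1-1/q},\qquad \|F(t)\|_\infty\le Ce^{2y(t)/(3\eps)}\|\rho_G(t)\|_\infty^{2/3}.
\]
\end{lemma}

\begin{proof}
Under the free law, $\mathbb EZ_t^q\le e^{q(q-1)y(t)/(4\eps)}$. Apply H\"older's inequality to $\int\varphi\rho(t)=\mathbb E[Z_t\varphi(X_t)]$ to get the first bound. The second follows from the case $q=4$ and \eqref{interp}.
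\end{proof}

\begin{lemma}\label{lem:stab}
If $f_{0,n}\to f_0$ in $\X_R$, then, uniformly on each interval $[0,T]$, we have $f_n\to f$ in $L^1$, $F_n\to F$ in $L^\infty$ and $(E_n,I_n,J_n)\to(E,I,J)$.
\end{lemma}

\begin{proof}
Let $T_n\le T$ be maximal with $\int_0^{T_n}\|F_n\|_\infty^2\le1+\int_0^T\|F\|_\infty^2$. By Lemmas \ref{lem:free}(a) and \ref{lem:gir}, $\|\rho_n\|_4$ and $\|F_n\|_\infty$ are bounded on $[0,T_n]$ uniformly in $n$. By \eqref{interp}, $\int|F_n-F|\rho\le C\|\rho_n-\rho\|_1$. Duhamel's formula and Lemma \ref{lem:free}(c) therefore give
\[
\|f_n(t)-f(t)\|_1\le\|f_{0,n}-f_0\|_1+C\int_0^t(t-s)^{-1/2}\|f_n(s)-f(s)\|_1\,ds,\qquad t\le T_n.
\]
By Gr\"onwall's lemma and \eqref{interp}, $\|f_n-f\|_1$ and $\|F_n-F\|_\infty$ tend to zero uniformly on $[0,T_n]$. Hence $T_n=T$ for large $n$. Finally, $P_n\to P$ uniformly, and \eqref{ode} is a linear system for $(E,I,J)$ with source $P$.
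\end{proof}

\section{Existence of a Gaussian halo}

We measure how far a probability density $g$ is from being spread out by
\[
\delta(g)=\inf_{h>0}\Big(h+\iint(g-h\M)_+\Big)\in[0,1].
\]
This functional is $1$-Lipschitz in $L^1$.

\begin{theorem}[Gaussian halo]\label{thm:halo}
For every solution there exists $m\in(0,1]$ such that
\[
\lim_{t\to\infty}\big\|\min\{f(t),N\Gamma(t)\}-m\Gamma(t)\big\|_1=0\qquad\text{for all }N\ge1.
\]
With $C$ depending only on $\eps$, we have
\begin{equation}\label{mdelta}
1-m\le C\delta(f(s))^{1/6}\qquad\text{for all }s\ge0.
\end{equation}
Moreover, if $m=1$, then $\|f(t)-\Gamma(t)\|_1\to0$ and $\delta(f(t))\to0$.
\end{theorem}

The proof rests on the fact that dilute matter is unlikely to be captured, whatever the rest of the mass does. We measure this with the triangular discrimination of Le Cam \cite{LC}.

\begin{lemma}\label{lem:dilute}
Let $0\le g_s\le h\M$, with $\|g_s\|_1\le1$ and $h\le1$. With $C$ depending only on $\eps$,
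\[
\sup_{t\ge s}\|U(t,s)g_s-S(t-s)g_s\|_1\le Ch^{1/6}.
\]
\end{lemma}

\begin{proof}
Split $|x|^{-2}$ at $|x|=1$. Since $\rho$ has mass one, $|F|\le F_1+F_2$ with $\|F_1\|_1+\|F_2\|_2\le C$. Hence
\begin{equation}\label{minF}
\int\min\{|F|,|F|^2\}\,dx\le\int(2F_1+4F_2^2)\,dx\le C.
\end{equation}
Assume $g_s\ne0$. Let $g=U(t,s)g_s$ and $G=S(t-s)g_s$, which is smooth and positive for $t>s$. Set $\theta=g/(g+G)$ and $w=\theta G$. The function $(a,b)\mapsto ab/(a+b)$ is homogeneous of degree one, and the chain rule gives
\[
\partial_tw+v\cdot\nabla_xw-\nabla_v\cdot(vw+\eps\nabla_vw-Fw)=2\eps(g+G)|\nabla_v\theta|^2+\theta^2F\cdot\nabla_vG.
\]
Where $|F|>1$, the right-hand side is at least $-|F||\nabla_vG|$. Where $|F|\le1$, we write
\[
\theta^2F\cdot\nabla_vG=\nabla_v\cdot(\theta^2GF)-2\theta GF\cdot\nabla_v\theta,
\]
so the right-hand side is at least $\nabla_v\cdot(\theta^2GF)-G|F|^2/(2\eps)$. These two regions do not depend on $v$.

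We integrate against cutoffs, removing first the one in $x$ and then the one in $v$. This is allowed because $0\le w\le G$. Since $w(s)=g_s/2$, Lemma \ref{lem:free}(a), (b) and \eqref{minF} yield
\[
\iint\frac{(g-G)^2}{g+G}=2\|g_s\|_1-4\iint w\le C\int_0^\infty(1+\tau^{-1/2})\min\{h,\tau^{-3/2}\}\,d\tau\le Ch^{1/3}.
\]
The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:halo}}]
Define
\[
m=\lim_{h\to0}\limsup_{t\to\infty}\iint\min\{f(t),h\M\}.
\]
For fixed $N$ and $h$ we have $N\Gamma(t)\le h\M$ when $t$ is large. Therefore
\begin{equation}\label{upper}
\limsup_{t\to\infty}\iint\min\{f,N\Gamma\}\le m.
\end{equation}
For $h\le1$ and $s\ge0$, let $g_s=\min\{f(s),h\M\}$ and $\mu=\|g_s\|_1$. Then $f(t)\ge U(t,s)g_s$, and Lemmas \ref{lem:dilute} and \ref{lem:free}(d) give
\begin{equation}\label{piece}
\limsup_{t\to\infty}\|U(t,s)g_s-\mu\Gamma(t)\|_1\le Ch^{1/6}.
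\end{equation}
Together with \eqref{upper}, this shows $\mu\le m+Ch^{1/6}$, which implies \eqref{mdelta}.

By the definition of $m$, we can choose $s$ so that $\mu\ge m-h$. Letting $h\to0$ in \eqref{piece}, we find $\iint(m\Gamma-f)_+\to0$. With \eqref{upper}, this proves the stated limit. If $m=1$, then $f$ and $m\Gamma$ have equal mass. Hence $\|f-\Gamma\|_1\to0$, and consequently $\delta(f(t))\to0$.

It remains to show $m>0$. Take a probability density $g^*\le h\M$, with $h$ so small that $Ch^{1/6}\le1/4$ in Lemma \ref{lem:dilute}. Since $f(1)>0$ almost everywhere, there is $\lambda\in(0,1)$ such that $g_1=\min\{f(1)/\lambda,g^*\}$ has mass at least $1/2$. Then $f(t)\ge\lambda U(t,1)g_1$, and \eqref{upper} gives $m\ge\lambda/4$.
\end{proof}

\section{Nonexistence of a bound remainder}

\begin{theorem}[evaporation under averaged bounds]\label{thm:gibbs}
Suppose that $\int_0^TP=O(T)$ and $\int_0^TD=o(T)$ as $T\to\infty$. Then $m=1$.
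\end{theorem}

\begin{remark}
If $D\equiv0$, then $f=\rho\M$ and $\eps\nabla\log\rho=\nabla\Phi$. This forces $\rho=ce^{\Phi/\eps}\ge c$, which is the contradiction of \cite[Theorem 3.1]{CDP}. We cannot reduce to this case by compactness, because the mass may sit in many clusters of unrelated sizes. We therefore truncate $\log(f/\M)$ at each level separately, in the manner of De Giorgi. Moments of renormalized equations are used for the diffusion limit in \cite{EM}.
\end{remark}

\begin{proof}[Proof of Theorem {\rm\ref{thm:gibbs}}]
Fix $N\ge1$ and let $T\ge2$. Constants $C$ do not depend on $N$, $k$ or $T$, while constants $C_N$ may depend on $N$. Let $u=f/\M$ and $z=(t,x)\in\R^4$. For $k\ge0$ set
\[
h_k=e^{(k-2)N},\qquad\Omega_k=\{h_k\le u<h_{k+1}\},\qquad\sigma_k(z)=\int\one_{\Omega_k}|\nabla_v\log u|^2f\,dv,
\]
and let $\sigma=\sum_k\sigma_k$. By assumption,
\[
\mathcal D:=\int_0^{3T}\!\!\int\sigma\,dx\,dt=o(T),\qquad\int_0^{3T}\!\!\int|F|^2\,dx\,dt\le CT.
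\]

\medskip
\textit{Step 1.} We derive an approximate Gibbs relation at each level.

Fix a nondecreasing $C^2$ function $\beta_1$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\beta(s)=N\beta_1(s/N)$, so that $|\beta'|+|\beta''|\le C\one_{(0,N)}$. Put
\[
b_k=\beta(\log(u/h_k)),\qquad\bar b_k(z)=\int b_k\M\,dv.
\]
Then $0\le\bar b_k\le N\rho/h_k$. The Gaussian Poincar\'e inequality gives
\begin{equation}\label{poin}
\int|b_k-\bar b_k|^2\M\,dv\le\eps\int|\nabla_vb_k|^2\M\,dv\le C\sigma_k/h_k.
\end{equation}
With $L=\eps\Delta_v-v\cdot\nabla_v$, the chain rule yields
\[
\partial_tb_k+v\cdot\nabla_xb_k=Lb_k-F\cdot\nabla_vb_k+\frac{F\cdot v}{\eps}\beta'+\eps(\beta'-\beta'')|\nabla_v\log u|^2.
\]
Let $v_0=1$ and $\phi_0=1$. For $i=1,2,3$ let $\phi_i(v)=c\sin v_i$, with $c$ chosen so that $\int v_i\phi_j\M\,dv=\delta_{ij}$ for $0\le i,j\le3$. Integrating the last equation against $\phi_j\M\,dv$, we obtain
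\begin{equation}\label{gibbs}
\nabla_z\bar b_k+\nabla_z\cdot R_k=s_k,\qquad(R_k)_{ij}=\int v_i\phi_j(b_k-\bar b_k)\M\,dv.
\end{equation}
By \eqref{poin}, $|R_k|\le C(\sigma_k/h_k)^{1/2}$. Since $\phi_j$ and $\nabla\phi_j$ are bounded,
\begin{equation}\label{source}
|s_k|\le C|F|\int\one_{\Omega_k}|v|\M\,dv+C|F|\int\one_{\Omega_k}|\nabla_v\log u|\M\,dv+C\Big(\frac{\sigma_k}{h_k}\Big)^{1/2}+C\frac{\sigma_k}{h_k}.
\end{equation}

\medskip
\textit{Step 2.} We construct test fields. Let
\[
\rho_k(z)=\one_{[T,2T]}(t)\,\one_{\{\Phi(z)\le N\}}\int\one_{\Omega_{k+1}}f\,dv\le h_{k+2}.
\]
Let $\psi_k=(4\pi^2|z|^2)^{-1}*\rho_k$ be its Newtonian potential in $\R^4$, and set $\xi_k=\nabla_z\psi_k$. We claim that
\begin{equation}\label{xi}
\|\nabla_z\xi_k\|_2^2=\|\rho_k\|_2^2\le h_{k+2}\|\rho_k\|_1,\qquad\sum_k\|\xi_k\|_2^2\le CT,\qquad\|\xi_k\|_\infty\le C_Nh_k^{1/2}.
\end{equation}

The first bound follows from Plancherel's identity. For the second, note that $\sum_k\rho_k\le\tilde\rho:=\rho\one_{[T,2T]}$. The Newtonian kernel is positive, and the symbol of $(-\Delta_z)^{-1}$ is at most that of $(-\Delta_x)^{-1}$. Hence
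\[
\sum_k\|\xi_k\|_2^2=\sum_k\int\rho_k\psi_k\le\int\tilde\rho\,(-\Delta_z)^{-1}\tilde\rho\le\int\tilde\rho\,(-\Delta_x)^{-1}\tilde\rho=\frac1{2\pi}\int_T^{2T}P.
\]
For the third, observe that a spatial ball of radius $r$ containing a point where $\Phi(t,\cdot)\le N$ has $\rho(t)$-mass at most $2Nr$. So every ball of radius $r$ in $\R^4$ has $\rho_k$-mass at most $C\min\{h_{k+2}r^4,Nr^2\}$. It follows that
\[
|\xi_k|\le C\int_0^\infty\min\{h_{k+2}r^4,Nr^2\}\,r^{-4}\,dr\le C(Nh_{k+2})^{1/2}.
\]

\medskip
\textit{Step 3.} We test \eqref{gibbs} and sum over the levels.

Let $\chi(t)$ be the piecewise linear cutoff equal to $1$ on $[T,2T]$ and to $0$ outside $[T-1,2T+1]$. All integrals in $z$ below are over $\operatorname{supp}\chi\times\R^3$. On this strip, $\bar b_k,R_k\in L^2$ and $s_k\in L^1+L^2$. Since $\xi_k\in H^1$ is bounded and continuous, $\chi\xi_k$ is an admissible test field. Using $\rho_k=-\nabla_z\cdot\xi_k$, we get
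\begin{equation}\label{tested}
\int\bar b_k\rho_k\le\int|s_k||\xi_k|+C\int|R_k|\big(|\xi_k|+|\nabla_z\xi_k|\big)+\int|\chi'|\,\bar b_k|\xi_k|.
\end{equation}
The sets $\Omega_k$ are disjoint. The first term of \eqref{source} therefore contributes, after summation, at most
\[
C\int|F|\sup_k|\xi_k|\le C\|F\|_{2}\Big(\sum_k\|\xi_k\|_2^2\Big)^{1/2}\le CT,
\]
with a constant independent of $N$.

All other terms are $o(T)$. Indeed, $h_k\le u$ on $\Omega_k$, so \eqref{xi} gives
\[
\sum_k|\xi_k|\int\one_{\Omega_k}|\nabla_v\log u|\M\,dv\le C_N\sum_k\int\one_{\Omega_k}u^{1/2}|\nabla_v\log u|\M\,dv\le C_N\sigma^{1/2}.
\]
Thus the second term of \eqref{source} contributes at most $C_N(T\mathcal D)^{1/2}$. Next, we use $h_k\ge e^{-2N}$, $h_{k+2}=e^{2N}h_k$ and $\sum_k\|\rho_k\|_1\le T$. With \eqref{xi} and the Cauchy--Schwarz inequality, these give
\begin{gather*}
\sum_k\int\Big(\frac{\sigma_k}{h_k}\Big)^{1/2}\big(|\xi_k|+|\nabla_z\xi_k|\big)\le C_N(T\mathcal D)^{1/2},\qquad\sum_k\int\frac{\sigma_k}{h_k}|\xi_k|\le C_N\mathcal D,\\
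\sum_k\int|\chi'|\,\bar b_k|\xi_k|\le C_N\sum_kh_k^{-1/2}\le C_N.
\end{gather*}

To bound the left-hand side of \eqref{tested} from below, note that $b_k=N$ on $\Omega_{k+1}$. By \eqref{poin},
\[
N\rho_k\le\bar b_k\rho_k+C(\sigma_k/h_k)^{1/2}(h_{k+2}\rho_k)^{1/2}.
\]
After integration and summation, the last term is again at most $C_N(T\mathcal D)^{1/2}$. Altogether,
\[
N\int_T^{2T}\!\!\iint f\,\one_{\{u\ge e^{-N},\ \Phi\le N\}}=N\sum_k\|\rho_k\|_1\le CT+o(T).
\]
The mass of the set $\{\Phi>N\}$ is at most $2P/N$. Consequently,
\[
\limsup_{T\to\infty}\frac1T\int_T^{2T}\delta(f(t))\,dt\le e^{-N}+\frac CN.
\]
Since $N$ is arbitrary, $\inf_s\delta(f(s))=0$, and \eqref{mdelta} gives $m=1$.
\end{proof}

\section{Sharp condition for collapse}

Consider the quantity
\begin{equation}\label{H}
H=E+2J+6I+\frac{3\eps}2=\frac12\iint\big(|v+2x|^2+2|x|^2\big)f\,dx\,dv+\frac{3\eps}2-P.
\end{equation}

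\begin{theorem}[sharp condition for collapse]\label{thm:collapse}
For every solution, the limit $A=-\lim_{t\to\infty}e^{-2t}E(t)$ exists in $[0,\infty)$, and the following are equivalent:
\[
{\rm(i)}\ H(t)<0\text{ for some }t\ge0,\qquad{\rm(ii)}\ A>0,\qquad{\rm(iii)}\ m<1.
\]
If they hold, then for large $t$ the quantities $e^{-2t}K$, $e^{-2t}P$ and $e^{-3t}\|f\|_\infty$ lie between two positive constants. Moreover, there are $c,L,C>0$ such that, for large $t$ and all $r>0$,
\begin{equation}\label{core}
\sup_{x}\int_{B_{Le^{-2t}}(x)}\rho(t)\ge c,\qquad\sup_x\int_{B_{re^{-2t}}(x)}\rho(t)\le Cr^{6/5}.
\end{equation}
If they fail, then $\int_0^tP=o(t)$.
\end{theorem}

\begin{remark}
Differential inequalities for the second moment are a classical route to finite-time blow-up; see \cite{CJ} for the Fokker--Planck setting. Here solutions are global. The virial identity instead has an unstable mode $e^{2t}$, and this is exactly the fastest growth that the bound on $\|f\|_\infty$ allows.
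\end{remark}

\begin{proof}[Proof of Theorem {\rm\ref{thm:collapse}}]
From \eqref{ode} we compute
\begin{equation}\label{Hode}
H'=2H-12I,\qquad H''+3H'+2H=12(E+J+I)+18\eps.
\end{equation}
Let $\Pi(t)=\int_0^tP$ and $\kappa(t)=e^{-t}-e^{-2t}\ge0$. Inserting \eqref{dil} into the second identity and solving it, we find
\begin{equation}\label{Hformula}
H(t)=18\eps t-12\int_0^t\kappa(t-s)\Pi(s)\,ds+O(1).
\end{equation}

\medskip
\textit{Step 1.} We show that $A$ exists and that (i) and (ii) are equivalent.

By \eqref{ode}, $E\le C(1+t)$. By \eqref{hls} and $\|f(t)\|_\infty\le Ce^{3t}$, we have $P\le Ce^tK^{1/2}$. Since $K=E+P$, it follows that $K+P\le Ce^{2t}$. The inequality $|J|\le2(IK)^{1/2}$ then gives $I+|J|\le Ce^{2t}$.

Thus $e^{-2t}H$ is bounded, and its derivative is $-12e^{-2t}I$. So it decreases to a finite limit, and $e^{-2t}I$ is integrable. The function $e^{-2t}I$ is also Lipschitz, so it tends to zero, and then so does $e^{-2t}J$. Hence $e^{-2t}E$ and $e^{-2t}H$ have the same limit $-A$. The upper bound on $E$ gives $A\ge0$. By monotonicity, $A>0$ if and only if (i) holds.

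\medskip
\textit{Step 2.} We show that (ii) implies the stated bounds and (iii).

For large $t$ we have $P\ge-E\ge Ae^{2t}/2$. The lower bounds on $K$ and $\|f\|_\infty$ follow from this, from \eqref{hls} and from the upper bounds of Step 1.

Let $\hat\rho(x)=e^{-6t}\rho(t,e^{-2t}x)$. This is a probability density, and $\|\hat\rho\|_{5/3}\le C$ by \eqref{hls}. H\"older's inequality gives the second bound in \eqref{core}. For $0<r<L$, splitting the kernel at the radii $r$ and $L$ gives
\[
A\le2e^{-2t}P=\iint\frac{\hat\rho(x)\hat\rho(y)}{|x-y|}\,dx\,dy\le Cr^{1/5}+\frac1r\sup_x\int_{B_L(x)}\hat\rho+\frac1L.
\]
Choosing $r$ small and $L$ large proves the first bound in \eqref{core}. That bound is incompatible with $\|f-\Gamma\|_1\to0$, so $m<1$.

\medskip
\textit{Step 3.} Suppose that $H\ge0$ for all times. We show that $m=1$ and $\Pi(t)=o(t)$.

Since $\Pi$ is nonnegative and nondecreasing,
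\begin{equation}\label{Pi}
\Pi(t)\int_0^1\kappa\le\int_0^{t+1}\kappa(t+1-s)\Pi(s)\,ds.
\end{equation}
Hence \eqref{Hformula} gives $H+\Pi\le C(1+t)$. From $E'=3\eps-2E-2P$ we deduce $E\ge-C-2\Pi$, and then $\int_0^tK\le C(1+t)$ by \eqref{ode}. The first identity in \eqref{Hode} gives $\int_T^{2T}I\le CT^2$ for $T\ge2$. So there is $s\in[T,2T]$ with $K(s)+P(s)+I(s)/T\le C$.

At that time, Jensen's inequality yields
\[
\iint f\log f\ge-\iint\Big(|v|^2+\frac{|x|^2}T\Big)f-\log\iint e^{-|v|^2-|x|^2/T}\ge-C\log T.
\]
By \eqref{diss}, $\int_0^TD\le C\log T$. Theorem \ref{thm:gibbs} now gives $m=1$.

Finally, $\|f-\Gamma\|_1\to0$ implies $\liminf_{t\to\infty}I(t)/t\ge3\eps$. Since $A=0$, we have $H(t)=12\int_t^\infty e^{-2(s-t)}I(s)\,ds$, and so $\liminf_{t\to\infty}H(t)/t\ge18\eps$. By \eqref{Hformula} and \eqref{Pi}, $\Pi(t)=o(t)$.
\end{proof}

\section{Existence of massless singularities}

\begin{theorem}[classification of solutions]\label{thm:class}
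Every $f_0\in\X$ belongs to exactly one of the following classes.
\begin{itemize}
\item[(E)] $\|f(t)-\Gamma(t)\|_1\to0$, $\|F(t)\|_\infty=O(t^{-1})$, and $\|\rho(t)\|_q=O(t^{-\frac32(1-1/q)})$ for all $q\in(1,\infty)$.
\item[(S)] $\|f(t)-\Gamma(t)\|_1\to0$ and $\int_0^tP=o(t)$, but
\[
\lim_{t\to\infty}\int_t^{t+1}\|F(s)\|_\infty^2\,ds=\infty,\qquad\lim_{t\to\infty}\sup_{t\le s\le t+1}\|\rho(s)\|_p=\infty\quad\text{for all }p>3.
\]
\item[(C)] The equivalent conditions of Theorem {\rm\ref{thm:collapse}} hold.
\end{itemize}
\end{theorem}

\begin{theorem}[threshold between evaporation and collapse]\label{thm:threshold}
Let $R>0$.
\begin{itemize}
\item[(a)] The data of class {\rm(E)} and the data of class {\rm(C)} form open subsets of $\X_R$.
\item[(b)] Every continuous path in $\X_R$ from class {\rm(E)} to class {\rm(C)} meets class {\rm(S)}. It also contains data of class {\rm(C)} with $1-m$ arbitrarily small.
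\item[(c)] For every $f_0\in\X$, the dilation $f_0^\lambda$ is of class {\rm(C)} for small $\lambda$, of class {\rm(E)} for large $\lambda$, and of class {\rm(S)} for at least one $\lambda$.
\end{itemize}
\end{theorem}

\begin{remark}
Since $\iint(m\Gamma-f)_+\to0$, the mass in any ball of fixed radius is at most $1-m+o(1)$. The cores in (b) therefore have arbitrarily small mass. We do not claim that the value of $\lambda$ in (c) is unique.
\end{remark}

Both theorems rely on a characterization of class (E) in finite time.

\begin{lemma}\label{lem:reg}
There is $c_0>0$, depending only on $\eps$, such that a solution is of class {\rm(E)} if and only if
\begin{equation}\label{crit}
\delta(f(s))^{2/3}\exp\Big(\frac4{3\eps}\int_s^{s+1}\|F\|_\infty^2\Big)<c_0\qquad\text{for some }s\ge0.
\end{equation}
A solution is also of class {\rm(E)} whenever $a=\int\esssup_xf_0\,dv$ is sufficiently small in terms of $\eps$.
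\end{lemma}

\begin{proof}
In class (E), the integral in \eqref{crit} is bounded and $\delta(f(s))\to0$. So \eqref{crit} holds for large $s$.

For the converse, let $y$ and $G$ be as in Lemma \ref{lem:gir}. That lemma gives
\begin{equation}\label{ricc}
-\frac d{dt}e^{-4y/(3\eps)}\le C\|\rho_G\|_\infty^{4/3}.
\end{equation}
Write $f(s)=\min\{f(s),h\M\}+(f(s)-h\M)_+$ and apply Lemma \ref{lem:free}(a) to each part. This shows
\[
\|\rho_G(s+\tau)\|_\infty\le C\min\{\delta(f(s)),\tau^{-3/2}\},\qquad\tau\ge1.
\]
Integrating \eqref{ricc}, we obtain, with $C_1$ depending only on $\eps$,
\[
e^{-4y(t)/(3\eps)}\ge e^{-4y(s+1)/(3\eps)}-C_1\delta(f(s))^{2/3},\qquad t\ge s+1.
\]
Take $c_0=1/C_1$. Then \eqref{crit} implies that $y$ is bounded, and Lemma \ref{lem:gir} gives the decay rates in (E). In particular $P\to0$ by \eqref{hls}, so $m=1$ by Theorem \ref{thm:collapse}.

For the last claim, take $s=0$ and $a\le1$. By Lemma \ref{lem:free}(a), $\int_0^\infty\|\rho_G\|_\infty^{4/3}\,dt\le Ca^{2/3}$. Since $y(0)=0$, inequality \eqref{ricc} shows that $y$ is bounded when $a$ is small.
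\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:class}}]
The three classes are clearly disjoint. Suppose that a solution is neither of class (C) nor of class (E). By Theorems \ref{thm:collapse} and \ref{thm:halo}, we have $\|f-\Gamma\|_1\to0$, $\int_0^tP=o(t)$ and $\delta(f(t))\to0$. By Lemma \ref{lem:reg}, condition \eqref{crit} fails at every time. Hence
\[
\int_t^{t+1}\|F\|_\infty^2\ge\frac\eps2\log\frac1{\delta(f(t))}-C\longrightarrow\infty.
\]
The claim on $\rho$ follows from $\|F\|_\infty\le C_p(1+\|\rho\|_p)$, which holds for $p>3$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:threshold}}]
By Lemma \ref{lem:stab}, both \eqref{crit} and the inequality $H(t)<0$ at a given time are open conditions on the data. This proves (a).

On a path as in (b), the parameters of class (C) form a nonempty, proper, open subset of an interval. This subset has a boundary point, and by (a) the corresponding datum $f_0$ is of class (S). Let $f_{0,n}\to f_0$ be data of class (C) on the path. For each $s$, \eqref{mdelta} and Lemma \ref{lem:stab} give
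\[
\limsup_{n\to\infty}(1-m_n)\le C\delta(f(s))^{1/6}.
\]
The right-hand side tends to zero as $s\to\infty$, which proves (b).

For the datum $f_0^\lambda$, with all quantities on the right evaluated at $f_0$,
\[
H(0)=K+2\lambda J+6\lambda^2I+\frac{3\eps}2-\frac P\lambda.
\]
This is negative for small $\lambda$. The number $a$ of Lemma \ref{lem:reg} scales like $\lambda^{-3}$, so $f_0^\lambda$ is of class (E) for large $\lambda$. On compact subintervals of $(0,\infty)$, the map $\lambda\mapsto f_0^\lambda$ is a continuous path in some $\X_R$. Thus (c) follows from (b).
\end{proof}

\section{Convergence to a Dirac mass for radial data}

We call $f_0$ \emph{radial} if $f_0(Qx,Qv)=f_0(x,v)$ for all rotations $Q$. By uniqueness this property is preserved, and Newton's theorem then gives $|F(t,x)|\le|x|^{-2}$.

\begin{theorem}[decomposition into core and halo]\label{thm:radial}
If $f_0\in\X$ is radial, then for every $r>0$,
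\[
\lim_{t\to\infty}\int_{|x|\le r}\rho(t)\,dx=1-m,\qquad\lim_{t\to\infty}\iint_{|x|>r}|f(t)-m\Gamma(t)|\,dx\,dv=0.
\]
\end{theorem}

\begin{remark}
Dilations preserve radial symmetry. By Theorem \ref{thm:threshold}, the dilations of any radial datum therefore produce Dirac masses of arbitrarily small positive weight.
\end{remark}

\begin{proof}[Proof of Theorem {\rm\ref{thm:radial}}]
Since $\iint(m\Gamma-f)_+\to0$, it is enough to show that $\liminf_{t\to\infty}\int_{|x|\le r}\rho\ge1-m$ for $r\in(0,1]$. Let
\[
O_r=\{(x,v):|x|\ge r,\ x\cdot v\ge-r|x|/4\}.
\]

\medskip
\textit{Step 1.} We show that the free process, started anywhere in $O_r$, never enters the open ball $B_{r/2}$ with probability at least some $c_r>0$.

Write $X_t=a_t+Y_t$, where $a_t=x+(1-e^{-t})v$ and $Y$ is the position of the free process started at $(0,0)$. First consider any starting point with $\inf_t|a_t|\ge L\ge4$. The Gaussian law of $Y_t$ gives
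\[
\mathbb P(|X_t|\le2)\le C(t+|a_t|^2)^{-3/2}.
\]
A path that enters $B_1$ has length at least one inside $B_2$. The fourth moment of $\dot Y_t$ is bounded, and $a_t$ moves monotonically along a segment. By H\"older's inequality, the probability of entering $B_1$ is therefore at most
\[
\mathbb E\int_0^\infty|\dot X_t|\one_{\{|X_t|\le2\}}\,dt\le C\int_0^\infty\frac{|\dot a_t|}{|a_t|^3}\,dt+C\int_0^\infty(t+L^2)^{-9/8}\,dt\le CL^{-1/4}.
\]
Fix $L$ so that this is at most $1/2$.

Now let $(x,v)\in O_r$ and $\omega=x/|x|$, so that $\omega\cdot a_t\ge3r/4$ for all $t$. The event
\[
\omega\cdot Y_t\ge-r/4\ \text{ on }[0,1],\qquad\omega\cdot Y_1\ge L,\qquad\omega\cdot\dot Y_1\ge0
\]
has positive probability, independent of $(x,v)$. On this event, $|X_t|\ge r/2$ for $t\le1$. Moreover, the process restarted at time $1$ has mean position
\[
a_{1+\tau}+Y_1+(1-e^{-\tau})\dot Y_1,
\]
whose component along $\omega$ is at least $L$. The claim follows from the Markov property.

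\medskip
\textit{Step 2.} We show that there is $c_r'>0$ with the following property. If \eqref{sde} is started at any time from any point of $O_r$, then its density $p(t)$ satisfies
\begin{equation}\label{escape}
\liminf_{t\to\infty}\iint\min\{p(t),\Gamma(t)\}\ge c_r'.
\end{equation}

On paths that avoid $B_{r/2}$, we may replace $F$ by $\tilde F=F\one_{\{|x|\ge r/2\}}$ in the Girsanov density $Z_t$. The field $\tilde F$ is bounded in $L^2_x\cap L^\infty_x$, uniformly in time. By Lemma \ref{lem:free}(a), the expectation of $\int|\tilde F|^2\,dt$ along the free process is thus bounded by a constant $C_r$.

By Chebyshev's inequality and Step 1, there is $\gamma_r\in(0,1)$ such that, for each $t$, the event $\{Z_t\ge\gamma_r\}$ has free probability at least $c_r/2$. Hence $p(t)\ge\gamma_r\tilde p(t)$, where $\tilde p(t)$ has mass at least $c_r/2$ and is dominated by the free density. Lemma \ref{lem:free}(d) gives \eqref{escape} with $c_r'=\gamma_rc_r/2$.

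\medskip
\textit{Step 3.} Let $\eta>0$. By the proof of Theorem \ref{thm:halo}, there are $s$ and $0\le g_s\le f(s)$ such that
\[
\|g_s\|_1\le m+\eta,\qquad\liminf_{t\to\infty}\iint\min\{U(t,s)g_s,\Gamma\}\ge m-\eta.
\]
Let $f_1(t)=U(t,s)(f(s)-g_s)$. Since
\[
\min\{f,2\Gamma\}\ge\min\{U(t,s)g_s,\Gamma\}+\min\{f_1,\Gamma\},
\]
inequality \eqref{upper} gives $\limsup_{t\to\infty}\iint\min\{f_1,\Gamma\}\le\eta$.

Start \eqref{sde} at time $s$ with distribution $f_1(s)$, and let $\nu$ be the mass of the paths that ever visit $O_r$. We apply the strong Markov property at the first visit. The concavity of $\min\{\cdot,\Gamma\}$, Fatou's lemma and \eqref{escape} then give $c_r'\nu\le\eta$.

On every other path, $\frac d{dt}|X_t|<-r/4$ whenever $|X_t|\ge r$. Such a path eventually stays in $\{|x|\le r\}$. Therefore
\[
\liminf_{t\to\infty}\int_{|x|\le r}\rho(t)\,dx\ge1-m-\eta-\eta/c_r',
\]
and letting $\eta\to0$ completes the proof.
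\end{proof}

\end{document}
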